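\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[The sharp HLS inequality for simplices]
{On the sharp Hardy--Littlewood--Sobolev inequality for simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the multilinear fractional integral on $\R^n$ whose kernel is a power of the volume of a $k$-dimensional simplex. For every $1\le k\le n$ and every nonzero power for which the kernel is locally integrable, we find the best constant and all optimisers in the forward or reversed inequality with equal Lebesgue exponents. We also classify all nonnegative $L^p$ solutions of the Euler--Lagrange system. The case $k=1$ contains the theorems of Lieb and of Chen--Li--Ou and Li. For $1<k<n$ there is neither conformal nor projective invariance. In its place we use a symmetry which is present only in the linearised equations. Two limiting cases give a sharp entropy inequality for random simplices and the sharp form of T.~Chen's geometric inequality for every $k$.
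\end{abstract}

\maketitle

\section{Introduction}

For $0<\lambda<n$ and $p=2n/(2n-\lambda)$, the Hardy--Littlewood--Sobolev inequality states that
\[
\int_{\R^n}\int_{\R^n}f(x)g(y)|x-y|^{-\lambda}\,dx\,dy\le C\|f\|_p\|g\|_p .
\]
Lieb \cite{Lieb} found the best constant and all optimisers. For $\lambda<0$ the inequality reverses, and its sharp form is due to Dou and Zhu \cite{DZ}; see also \cite{B15,NN}.

Distance is the volume of a one-dimensional simplex. For $1\le k\le n$ let
\[
\Delta(x_0,\dots,x_k)=|(x_1-x_0)\wedge\dots\wedge(x_k-x_0)|,\qquad x_j\in\R^n .
\]
This is $k!$ times the volume of the simplex with these vertices, and is written $\det(x_0,\dots,x_k)$ in \cite{Chen,Gr}. The kernel $\Delta^{-\lambda}$ is locally integrable exactly when $\lambda<n-k+1$. Put
\[
J(f_0,\dots,f_k)=\int_{(\R^n)^{k+1}}\prod_{j=0}^kf_j(x_j)\,\Delta(x_0,\dots,x_k)^{-\lambda}\,dx,
\qquad \frac1p=1-\frac{k\lambda}{n(k+1)} .
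\]
The value of $p$ is forced by scaling in the inequalities
\begin{align}
J(f_0,\dots,f_k)&\le C\prod_{j=0}^k\|f_j\|_p&&(0<\lambda<n-k+1),\label{fwd}\\
J(f_0,\dots,f_k)&\ge C\prod_{j=0}^k\|f_j\|_p&&(\lambda<0).\label{rev}
\end{align}
Such forms arise in the work of Drury \cite{Dru} and Christ \cite{Ch84} on the $k$-plane transform. Gressman \cite{Gr} studied both inequalities for general measures. T.~Chen \cite{Chen} replaced the integral by a supremum, and found the best constants for $k=1$ and $k=n$. This leads to three questions.

\medskip
\noindent{\bf Question 1.} What are the best constants and the optimisers in \eqref{fwd} and \eqref{rev}?
\medskip

For $k=1$ the problem is conformally invariant. For $k=n$ it is projectively invariant, and Valdimarsson \cite{Val} found the best constant and the optimisers in \eqref{fwd}; see also Beckner \cite{B95}. In both cases the method of competing symmetries of Carlen and Loss \cite{CL90} applies. For $1<k<n$ both invariances are lost. In this range the only best constant we know of in the literature is for $k=2$, $\lambda=n-2$, and it comes from Baernstein and Loss \cite{BL}.

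We answer Question 1 completely. Write
\[
S=\frac{n(k+1)}{2k},\qquad F(x)=(1+|x|^2)^{-S+\lambda/2},\qquad
Z=\int_{\R^n}\frac{dx}{(1+|x|^2)^{S}}=\frac{\pi^{n/2}\,\Gamma(\frac n{2k})}{\Gamma(S)} .
\]
Call an invertible affine map of $\R^n$ \emph{admissible} if it is a similarity, or if $k=n$. Theorem \ref{main} states that the best constant in both inequalities is
\begin{equation}\label{const}
C_{n,k,\lambda}=Z^{k\lambda/n}B(\lambda),\qquad
B(\lambda)=\prod_{i=0}^{k-1}
\frac{\Gamma(\frac{n-i-\lambda}2)\,\Gamma(S)}{\Gamma(\frac{n-i}2)\,\Gamma(S-\frac\lambda2)},
\end{equation}
and that the optimisers are exactly $f_j=c_jF\circ L$ with $c_j>0$ and $L$ admissible.

When $\lambda=n-m$ is a positive integer, Drury's identity expresses $J(f,\dots,f)$ as a multiple of $\|T_mf\|_{k+1}^{k+1}$, where $T_m$ is the $m$-plane transform. At these values $F$ is the optimiser conjectured in \cite{BL}. The endpoint of that conjecture, proved by Christ \cite{Ch14} and Drouot \cite{Dro}, lies outside the range $\lambda<n-k+1$.

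\medskip
\noindent{\bf Question 2.} Does the Euler--Lagrange system have solutions which are not optimisers?
\medskip

For the single equation with $k=1$ this was asked by Lieb, and answered by Chen, Li and Ou \cite{CLO} and Li \cite{Li}. Theorem \ref{class} shows that there are no other nonnegative solutions in $L^p$, for any $k$ and either sign of $\lambda$.

\medskip
\noindent{\bf Question 3.} Which sharp inequalities appear as $\lambda\to0$ and $\lambda\to-\infty$?
\medskip

The answers are Corollaries \ref{log} and \ref{sup}. The first extends the logarithmic inequality of Carlen--Loss \cite{CL92} and Beckner \cite{B93}. The second joins Theorems 4.1 and 4.6 of \cite{Chen} in one family.

Section 2 proves that optimisers exist, following the scheme of \cite{Lieb}. Section 3 contains the main idea. At a radial solution $f$, translations give a positive solution of a linear system. We show that $x\cdot\nabla f+(2S-\lambda)f$ gives a second one. For $k=n$ this reflects projective invariance, but it remains true when that invariance fails. A Perron--Frobenius argument makes the two solutions proportional, and this determines $f$. Positivity of the translation mode is a familiar tool in uniqueness and nondegeneracy proofs, as in \cite{Len}; see also \cite{Lu} for Perron--Frobenius arguments in the bilinear problem. Section 4 proves that every solution is radial after an admissible change of variables. Section 5 collects the sharp inequalities.

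Throughout, $\lambda<n-k+1$ and $\lambda\ne0$. The functions $f_j$ are nonnegative, $f^*$ is the symmetric decreasing rearrangement, and $\sup$ of a function is the essential supremum. We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. We set
\[
N=\frac n2,\qquad \alpha=\frac\lambda2,\qquad \beta=N-\alpha,\qquad a=S-\alpha=\beta+\frac Nk .
\]
Then $ap=S$, $a(p-1)=\alpha$ and $0<p<k+1$. Finally,
\[
\jp x=(1+|x|^2)^{1/2},\qquad d\rho=F^p\,dx=\jp x^{-2S}dx,\qquad
D=\frac{\Delta(x_0,\dots,x_k)}{\jp{x_0}\cdots\jp{x_k}} .
\]
Neither $\rho$ nor $D$ depends on $\lambda$. Since $\Delta\le|(x_0,1)\wedge\dots\wedge(x_k,1)|$, we have $D\le1$.

\section{Existence of optimisers for determinant forms}

Consider the system
\begin{equation}\label{EL}
f_i(x_i)^{p-1}=H_i(x_i):=\int_{(\R^n)^k}\Delta^{-\lambda}\prod_{j\ne i}f_j(x_j)\,dx_j
\quad\text{a.e.},\qquad 0\le i\le k,
\end{equation}
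where $0^{p-1}=\infty$ if $p<1$. By a \emph{solution} we mean a tuple of nonnegative, nonzero functions in $L^p(\R^n)$ satisfying \eqref{EL}. If $Lx=Mx+v$ is admissible, then $f_j\mapsto f_j^L=|\det M|^{1/p}f_j\circ L$ preserves the norms, the form $J$ and the set of solutions.

\begin{theorem}\label{exist}
The best constants in \eqref{fwd} and \eqref{rev} are finite and positive, and are attained by symmetric decreasing functions. Every optimiser becomes a solution of \eqref{EL} after its components are multiplied by suitable positive constants.
\end{theorem}

We need two explicit integrals and a rearrangement inequality.

\begin{lemma}\label{gauss}
Let $A=\prod_{i=0}^{k-1}\Gamma(\frac{n-i-\lambda}2)/\Gamma(\frac{n-i}2)$. For $t_0,\dots,t_k>0$,
\begin{equation}\label{lap}
J(e^{-t_0|x|^2},\dots,e^{-t_k|x|^2})=\pi^{N(k+1)}A\,(t_0\cdots t_k)^{-\beta}(t_0+\dots+t_k)^{-\alpha}.
\end{equation}
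Moreover, for almost every $x_0$,
\begin{equation}\label{mom}
\int_{(\R^n)^k}D^{-\lambda}\,d\rho(x_1)\cdots d\rho(x_k)=Z^kB(\lambda).
\end{equation}
\end{lemma}

\begin{proof}
Let $X_j$ be independent centred Gaussian vectors with covariance $(2t_j)^{-1}I$. The matrix with columns $X_j-X_0$ has independent Gaussian rows, whose common covariance $\Sigma$ satisfies $\det\Sigma=2^{-k}\sum t_j/\prod t_j$. By Gram--Schmidt orthogonalisation, $\Delta(X_0,\dots,X_k)^2/\det\Sigma$ is a product of independent $\chi^2$ variables with $n,\dots,n-k+1$ degrees of freedom. Taking the moment of order $-\alpha$ gives \eqref{lap}.

Next insert $F(x)=\Gamma(a)^{-1}\int_0^\infty t^{a-1}e^{-t(1+|x|^2)}dt$ in \eqref{lap}. As $a-\beta=N/k$, Dirichlet's integral gives
\[
J(e^{-t_0|x|^2},F,\dots,F)=\frac{\pi^{N(k+1)}A\,\Gamma(N/k)^k}{\Gamma(a)^k\,\Gamma(N)}\,
t_0^{-\beta}\int_0^\infty T^{N-1}e^{-T}(t_0+T)^{-\alpha}dT .
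\]
The substitution $T=t_0|x|^2$ turns this into $Z^kB(\lambda)\int e^{-t_0|x|^2}\jp x^{-\lambda}dx$. The left side of \eqref{mom} is radial in $x_0$, so \eqref{mom} follows from uniqueness of the Laplace transform.
\end{proof}

Fix a unit vector $e$ and write $x_j=x_j'+z_je$ with $x_j'\in e^\perp$. Expanding the wedge product gives
\begin{equation}\label{fibre}
\Delta(x)^2=\Delta(x')^2+Q_{x'}(z),
\end{equation}
where $Q_{x'}$ is a positive semidefinite quadratic form on $\R^{k+1}$. For almost every $x'$ the following holds.
\begin{itemize}
\item If $k<n$, then $\Delta(x')>0$, and $Q_{x'}(z)=0$ exactly when $z_0=\dots=z_k$.
\item If $k=n$, then $\Delta(x')=0$, and $Q_{x'}$ is the square of a linear form with no zero coefficient. It vanishes exactly when $z_j=\ell(x_j')$ for all $j$ and some affine function $\ell$ on $e^\perp$.
\end{itemize}

\begin{lemma}\label{rearr}
We have $J(f_0,\dots,f_k)\le J(f_0^*,\dots,f_k^*)$ if $\lambda>0$, and the opposite inequality if $\lambda<0$. For centred balls $U_j$ of volume $V_j$,
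\begin{equation}\label{balls}
J(\chi_{U_0},\dots,\chi_{U_k})\sim\prod_{j=0}^kV_j^{1/p}\Big(\frac{\min_iV_i}{V_j}\Big)^{\varepsilon},
\qquad \varepsilon=\frac{\lambda}{n(k+1)} .
\end{equation}
\end{lemma}

\begin{proof}
We use Christ's form of the Rogers--Brascamp--Lieb--Luttinger inequality \cite{Ch84,PP}: if $K\ge0$ and $z\mapsto K(x_0'+z_0e,\dots,x_k'+z_ke)$ is even and quasi-concave for all $e$ and $x'$, then $\int K\prod f_j\le\int K\prod f_j^*$. By \eqref{fibre} it applies to $K=\chi_{\{\Delta\le s\}}$. Apply it to characteristic functions of sets of finite measure, pass to $1-K$ if $\lambda<0$, and use the layer cake representation. This proves the first statement.

Let $r_j$ be the radii, with $r_0$ the smallest. The right side of \eqref{balls} is a constant times $r_0^\lambda\prod r_j^{n-\lambda}$. The upper bound follows from \eqref{lap} and $\chi_{U_j}\lesssim e^{-|x|^2/r_j^2}$. For the lower bound write $\Delta=\prod_{j\ge1}\operatorname{dist}(x_j,\operatorname{aff}(x_0,\dots,x_{j-1}))$. Whatever the earlier points are, the $j$-th factor is comparable to $r_j$ on at least half of $U_j$.
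\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
By Lemma \ref{rearr} we may restrict to symmetric decreasing functions. For such $f$ and $l\in\mathbb Z$, let $c_l(f)$ be $2^{l/p}$ times the value of $f$ on the boundary of the centred ball of volume $2^l$. Then $\sum_lc_l(f)^p\sim\|f\|_p^p$.

(a) Let $\lambda>0$. By \eqref{balls}, and H\"older's inequality for fixed differences $l_j-l_0$,
\begin{equation}\label{dyad}
J(f_0,\dots,f_k)\lesssim\sum_{l_0,\dots,l_k}2^{-\varepsilon(\max l_j-\min l_j)}\prod_jc_{l_j}(f_j)
\lesssim\prod_j\|c(f_j)\|_{\ell^{k+1}} .
\end{equation}
Since $p<k+1$, the best constant is finite. Take a maximising sequence with $\|f_j^{(m)}\|_p=1$. By \eqref{dyad}, $\max_lc_l(f_0^{(m)})\gtrsim1$, and after a dilation $c_0(f_0^{(m)})\gtrsim1$. Also $f_j^{(m)}\lesssim|x|^{-n/p}$. By Helly's theorem we may assume that $f_j^{(m)}\to f_j$ a.e., with $f_0\ne0$.

Put $r_j^{(m)}=f_j^{(m)}-f_j$ and expand $J$. Each term containing both an $f_i$ and an $r_j^{(m)}$ tends to zero. Indeed, by boundedness of $J$ we may suppose that $f_i$ is bounded with bounded support. Dominated convergence then applies, because the middle expression in \eqref{dyad} is finite when all the other functions are $|x|^{-n/p}$.

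Let $\theta_j=\|f_j\|_p^p$, and let $\theta>0$ be the average of the $\theta_j$. The Brezis--Lieb lemma gives $\|r_j^{(m)}\|_p^p\to1-\theta_j$. Hence
\[
1\le\prod_j\theta_j^{1/p}+\prod_j(1-\theta_j)^{1/p}\le\theta^{(k+1)/p}+(1-\theta)^{(k+1)/p}.
\]
Thus $\theta=1$, and $(f_j)$ is an optimiser.

(b) Let $\lambda<0$, and let $(f_j)$ be a member of a minimising sequence with $\|f_j\|_p=1$. By \eqref{balls},
\[
\prod_jc_{l_j}(f_j)\lesssim2^{-|\varepsilon|(\max l_j-\min l_j)}\qquad\text{for all }l_0,\dots,l_k .
\]
Let $M_j=\max_lc_l(f_j)\lesssim1$ be attained at $L_j$, and put $M=\prod M_j$. For $i\ne j$ we get
\begin{equation}\label{decay}
c_l(f_i)\le M_i\min\big(1,\,CM^{-1}2^{-|\varepsilon||l-L_j|}\big).
\end{equation}
Summing $p$-th powers gives $1\lesssim M_i^p\log(2+1/M)$. Multiplying over $i$ shows that $M\gtrsim1$. Taking $l=L_i$ in \eqref{decay} now gives $|L_i-L_j|\lesssim1$. After a dilation, $c_l(f_i)\lesssim2^{-|\varepsilon||l|}$, so the whole sequence is dominated by one function in $L^p$. Helly's theorem, dominated convergence for the norms and Fatou's lemma for $J$ produce a minimiser. In particular the minimum is positive.

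(c) Let $(f_j)$ be any optimiser with unit norms, and let $C$ be the best constant. Then $f_i$ extremises $\int fH_i$ subject to $\|f\|_p=1$. The equality case of H\"older's inequality, or of its reverse when $p<1$, gives $H_i=Cf_i^{p-1}$. As $p-1\ne k$, multiplying all the functions by one constant removes $C$.
\end{proof}

\section{Radial solutions of the Euler--Lagrange system}

\begin{theorem}\label{radial}
If a solution of \eqref{EL} consists of symmetric decreasing functions, then $f_j(x)=c_j(\tau+|x|^2)^{-a}$ for some $\tau>0$ and $c_j>0$.
\end{theorem}

Fix such a solution and write $f_j(x)=\phi_j(|x|^2)$.

\begin{lemma}
Each $\phi_i$ has a positive, locally absolutely continuous representative on $(0,\infty)$.
\end{lemma}

\begin{proof}
Rescale the variables of integration in \eqref{EL} by $|x|$ and use polar coordinates in $\R^{nk}$. This gives
\[
|x|^{-2k\beta}H_i(x)=\int_{\mathbb S^{nk-1}}\int_0^\infty G_\omega(|x|r)\,w_\omega(r)\,dr\,d\omega ,
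\]
where $w_\omega\ge0$ and $G_\omega(s)=\prod_{j\ne i}f_j(s\omega_j)$ decreases to zero. Write $G_\omega(s)=\nu_\omega((s,\infty))$ a.e. The inner integral is then $\int_{|x|}^\infty\int w_\omega(s/v)sv^{-2}\,d\nu_\omega(s)\,dv$. So the left side has the form $\int_{|x|}^\infty g$ with $g\ge0$. It is positive. It is finite for arbitrarily small $|x|$ by \eqref{EL}, and hence for all $x\ne0$. Now use \eqref{EL} again.
\end{proof}

Define
\[
\mu_j=-\phi_j'\ge0,\qquad \eta_j(u)=a\phi_j(u)+u\phi_j'(u),\qquad
w_j(u)=\frac{c_n}{a}\,\phi_j(u)^{p-2}u^N,
\]
where $c_n=|\mathbb S^{n-1}|/2$. The next lemma is the substitute for conformal invariance.

\begin{lemma}\label{two}
There are kernels $W_{ij}(u,v)=W_{ji}(v,u)>0$, $i\ne j$, such that the system
\begin{equation}\label{lin}
w_i(u)\zeta_i(u)=\sum_{j\ne i}\int_0^\infty W_{ij}(u,v)\zeta_j(v)\,dv\quad\text{a.e.},\qquad 0\le i\le k,
\end{equation}
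holds, with absolutely convergent integrals, both for $\zeta_j=\mu_j$ and for $\zeta_j=\eta_j$.
\end{lemma}

\begin{proof}
Let $m(u_0,\dots,u_k)$ be the density of the image of $\Delta^{-\lambda}dx$ under $u_j=|x_j|^2$. It is positive on $(0,\infty)^{k+1}$, symmetric, and homogeneous of degree $ka-k-1$. Extend it by zero and put
\[
m_1(u)=\int_0^\infty m(u_0-s,\dots,u_k-s)\,ds,\qquad
W_{ij}(u_i,u_j)=\int m_1(u)\prod_{l\ne i,j}\phi_l(u_l)\,du_l .
\]
The Laplace transform $\mathcal L(t)$ of $m$ is the right side of \eqref{lap}, and that of $m_1$ is $\mathcal L(t)/\sum t_j$. Therefore
\begin{equation}\label{key}
\alpha\,\partial_0m_1=\partial_0(u_0m)-\beta m
\end{equation}
in the sense of distributions, since both sides have Laplace transform $\alpha t_0\mathcal L(t)/\sum t_j$.

It suffices to treat $i=0$. For $\psi\in C_c^\infty(0,\infty)$ let
\[
I(\psi)=\int\psi(u_0)\prod_{j\ge1}\phi_j(u_j)\,m(u)\,du=c_n\int_0^\infty\psi\,\phi_0^{p-1}u^{N-1}du,
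\]
where the second equality is \eqref{EL}. Let $I_1(\psi)$ be the first integral with $m_1$ in place of $m$. Thus
\[
I_1(\psi)=\int_0^\infty\!\!\int\psi(u_0+s)\prod_{j\ge1}\phi_j(u_j+s)\,m(u)\,du\,ds .
\]
This converges absolutely, because $s$ stays bounded, $|\psi|\lesssim\phi_0$, the $\phi_j$ decrease, and $J(f_0,\dots,f_k)=\|f_0\|_p^p<\infty$. Testing \eqref{key} against $\psi(u_0)$ gives an identity between locally integrable functions of $u_1,\dots,u_k$. Integrating it against $\prod_{j\ge1}\phi_j$ gives
\begin{equation}\label{id1}
\alpha I_1(\psi')=I(u\psi'+\beta\psi).
\end{equation}

Write $P(\psi,\zeta)=\sum_{j\ge1}\iint\psi(u)W_{0j}(u,v)\zeta_j(v)\,du\,dv$, and take $\psi\ge0$. We claim that
\begin{align}
P(\psi,\mu)&=I(\psi)+I_1(\psi'),\label{id2}\\
P(\psi,u\mu)&=I_1\big(u\psi'+(ka+1)\psi\big).\label{id3}
\end{align}
For \eqref{id2}, integrate the derivative of $s\mapsto\psi(u_0+s)\prod_{j\ge1}\phi_j(u_j+s)$ over $s>0$, and then against $m$. For \eqref{id3}, note that in polar coordinates $m_1\,du$ has radial part $r^{ka}dr$, and integrate by parts in $r$. The terms containing $\mu_j$ are nonnegative, so Tonelli's theorem justifies both steps and shows that these terms are finite.

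By \eqref{id1} and \eqref{id2},
\[
\alpha P(\psi,\mu)=I(u\psi'+N\psi)=c_n\int(u^N\psi)'\phi_0^{p-1}du
=c_n(p-1)\int\psi\,\phi_0^{p-2}\mu_0\,u^Ndu .
\]
Since $p-1=\alpha/a$, this is \eqref{lin} for $\mu$.

Next, $\eta=a\phi-u\mu$ and $P(\psi,\phi)=kI_1(\psi)$. So \eqref{id3} gives $P(\psi,\eta)=-I_1((u\psi)')$. Apply \eqref{id1} to $u\psi$:
\begin{align*}
\alpha P(\psi,\eta)&=-c_n\int\big[(u^{N+1}\psi)'-\alpha u^N\psi\big]\phi_0^{p-1}du\\
&=c_n\int\psi\,\phi_0^{p-2}\big[(p-1)u\phi_0'+\alpha\phi_0\big]u^Ndu=\alpha\int\psi\,w_0\eta_0\,du .
\end{align*}
This is \eqref{lin} for $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{radial}]
No $\mu_j$ vanishes identically, so \eqref{lin} shows that $\mu_j>0$ a.e. By Tonelli's theorem,
\begin{equation}\label{fin}
\int_0^\infty\phi_j^{p-1}\mu_j\,u^Ndu=\frac Np\int_0^\infty\phi_j^p\,u^{N-1}du<\infty .
\end{equation}
For $\tau\ge0$ put $\zeta_j=\eta_j-\tau\mu_j$. This solves \eqref{lin}, so its positive parts satisfy
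\begin{equation}\label{sub}
w_i(u)\zeta_i^+(u)\le\sum_{j\ne i}\int W_{ij}(u,v)\zeta_j^+(v)\,dv .
\end{equation}
Multiply by $\mu_i$, integrate, and sum over $i$. By the symmetry of $W$ and \eqref{lin} for $\mu$, both sides become $\sum_j\int w_j\mu_j\zeta_j^+$. This is finite by \eqref{fin}, since $\zeta_j^+\le a\phi_j$. So equality holds a.e.\ in \eqref{sub}. As the kernels are strictly positive, either every $\zeta_j^+$ vanishes a.e., or every $\zeta_j^+$ is positive a.e.

Thus for each $\tau\ge0$, either $\eta_j/\mu_j\le\tau$ a.e.\ for all $j$, or $\eta_j/\mu_j>\tau$ a.e.\ for all $j$. At $\tau=0$ the second alternative holds, because \eqref{fin} gives
\[
\int\eta_j\phi_j^{p-1}u^{N-1}du=\frac{S-N}{p}\int\phi_j^p\,u^{N-1}du>0 .
\]
Hence all the ratios $\eta_j/\mu_j$ are equal a.e.\ to one constant $\tau>0$. This means $(u+\tau)\phi_j'+a\phi_j=0$, and so $\phi_j=c_j(u+\tau)^{-a}$.
\end{proof}

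\section{General solutions of the Euler--Lagrange system}

\begin{theorem}\label{class}
The solutions of \eqref{EL} are exactly
\[
f_0=\dots=f_k=\big(Z^kB(\lambda)\big)^{-1/(k+1-p)}F^L,\qquad L\text{ admissible}.
\]
\end{theorem}

We first prove decay and regularity, and then symmetry. Constants may now depend on the solution. With $G_j=f_j/F\in L^p(\rho)$, the system reads
\begin{equation}\label{ELG}
G_i(x_i)^{p-1}=\int D^{-\lambda}\prod_{j\ne i}G_j(x_j)\,d\rho(x_j).
\end{equation}

\begin{lemma}\label{sets}
Let $\lambda>0$. There is $\delta>0$ such that, if $|\theta_j|\le k\delta$ and $\sum\theta_j=0$, then for all measurable sets $E_j$,
\begin{equation}\label{rwt}
\int_{E_0\times\dots\times E_k}D^{-\lambda}\,d\rho^{k+1}\lesssim\prod_j\rho(E_j)^{1/p+\theta_j}.
\end{equation}
\end{lemma}

\begin{proof}
If $k\delta\le\varepsilon$, Lemma \ref{rearr} gives $J(\chi_{E_0},\dots,\chi_{E_k})\lesssim\prod|E_j|^{1/p+\theta_j}$. Map $x$ to $\xi=(x,1)/\jp x\in\mathbb S^n$. Surface measure becomes $d\sigma=\jp x^{-n-1}dx$, and
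\[
|\xi_0\wedge\dots\wedge\xi_k|=D\cdot h,\qquad 1\le h\le\min_j\jp{x_j},
\]
where $h$ is the distance from the origin to the affine span of the points $(x_j,1)$. For all subsets $E_j$ of the sphere we have
\begin{equation}\label{sph}
\int_{E_0\times\dots\times E_k}|\xi_0\wedge\dots\wedge\xi_k|^{-\lambda}d\sigma^{k+1}\lesssim\prod_j\sigma(E_j)^{1/p+\theta_j}.
\end{equation}
Indeed, by compactness it is enough to prove this near each tuple. After a rotation and changes of sign, the tuple lies in the open upper hemisphere, and near it \eqref{sph} is the Euclidean estimate. If $k=n$, then $h=1$ and $\rho=\sigma$, so we are done.

Let $k<n$. Suppose first that $E_j\subset\{R_j\le\jp x<2R_j\}$ with dyadic $R_j\ge1$. Put $R=\min R_j$ and $r_j=R_j/R$. On the sets $E_j/R$ we have $\jp{x_j}\sim r_j$, and hence $h\sim1$. Applying \eqref{sph} to them and scaling back gives
\[
J(\chi_{E_0},\dots,\chi_{E_k})\lesssim\prod_jr_j^{\,n+1-\lambda}\big(r_j^{-n-1}|E_j|\big)^{1/p+\theta_j}.
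\]
The left side of \eqref{rwt} is $J(F\chi_{E_0},\dots,F\chi_{E_k})$. Here $F\sim R_j^{-2S/p}$ on $E_j$, and $|E_j|\sim R_j^{2S}\rho(E_j)$. As $\sum\theta_j=0$, that side is therefore at most a constant times
\[
\prod_jr_j^{-\kappa+(2S-n-1)\theta_j}\rho(E_j)^{1/p+\theta_j},\qquad \kappa=\frac{\lambda(n-k)}{n(k+1)}>0 .
\]
For small $\delta$ the exponents of the $r_j$ are at most $-\kappa/2$. Now split general sets into dyadic pieces. Sum over $R$ for fixed $(r_j)$ by H\"older's inequality, using $(k+1)/p>1$, and then sum over $(r_j)$.
\end{proof}

\begin{lemma}\label{bounds}
Every solution satisfies $f_j\sim F$ a.e.
\end{lemma}

\begin{proof}
Let $\lambda<0$. Choose bounded sets $E_j$ of positive measure on which $f_j\gtrsim1$. Recall that $\Delta$ is the norm of a multilinear function of the vectors $(x_j,1)$. So $\int_{\prod_{j\ne i}E_j}\Delta^{|\lambda|}$, as a function of $(x_i,1)$, extends to a continuous function on $\R^{n+1}$ which is homogeneous of degree $|\lambda|$ and positive away from $0$. Hence $H_i\gtrsim\jp{x}^{|\lambda|}$, that is, $G_i\lesssim1$. Then \eqref{ELG} and $D\le1$ give $G_i\gtrsim1$.

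Let $\lambda>0$. Now $G_i\gtrsim1$ is immediate from \eqref{ELG} and $D\le1$. Put $G=\max_jG_j$. Then $G^{p-1}\le T(G,\dots,G)$, where $T$ is the $k$-linear operator in \eqref{ELG}.

Let $g_l$, $l\ge1$, be the value at $2^{-l}Z$ of the decreasing rearrangement of $G$ with respect to $\rho$, and let $g_0=0$. Partition $\R^n$, up to a null set, into sets $E_l$ with $\rho(E_l)=2^{-l}Z$ and $g_{l-1}\le G\le g_l$ on $E_l$. The numbers $c_l=2^{-l/p}g_l$ are positive and tend to zero. Integrate the inequality for $G$ over $E_{l+1}$, and apply Lemma \ref{sets} to $E_{l+1},E_{l_1},\dots,E_{l_k}$ with $\theta_j=\delta\operatorname{sgn}(l_j-l)$ for $j\ge1$. We obtain
\[
c_l^{\,p-1}\lesssim\Big(\sum_m2^{-\delta|l-m|}c_m\Big)^k\lesssim e_l^{\,k},
\qquad e_l=\max_m2^{-\delta|l-m|/2}c_m .
\]
The sequence $e_l$ is an envelope in the sense of Tao \cite{Tao}. Since $e_l\to0$ and $k>p-1$, there is $l_0$ with $c_l<e_l$ for $l>l_0$. If the maximum defining $e_l$ is attained at $m$, then $e_l\ge2^{-\delta|l-m|/2}e_m$ gives $c_m\ge e_m$, so $m\le l_0$. Hence $c_l\le e_l\lesssim2^{-\delta l/2}$, and $G\in L^s(\rho)$ for some $s>p$.

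By Theorem \ref{exist}, $T$ maps $L^p(\rho)^k$ to $L^{p'}(\rho)$. Choose a finite $q>p$ with $\lambda q'<n-k+1$. By H\"older's inequality and \eqref{mom} with exponent $\lambda q'$, $T$ maps $L^q(\rho)^k$ to $L^\infty$. If $1/s=(1-\vartheta)/p+\vartheta/q$ with $0<\vartheta<1$, multilinear interpolation gives $G^{p-1}\in L^{p'/(1-\vartheta)}$, that is, $G\in L^{p/(1-\vartheta)}$. This lowers $1/s$ by $\vartheta/q$, and so increases $\vartheta$. After finitely many steps $G\in L^q$, and then $G\in L^\infty$.
\end{proof}

\begin{lemma}\label{lip}
Every solution is locally Lipschitz, and $\jp x|\nabla f_j|\lesssim F$.
\end{lemma}

\begin{proof}
Let $Lx=Mx+v$ be a similarity with $\|M-I\|+|v|\le t$, where $t$ is small. By Lemma \ref{bounds}, $f_j^L\sim F$ uniformly, so $\omega=\max_j\|(f_j^L-f_j)/F\|_\infty$ is finite. Both tuples solve \eqref{EL}, and therefore
\[
\frac{|f_i^L-f_i|}{F}(x_i)\lesssim
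\Big|\int D^{-\lambda}\Big(\prod_{j\ne i}f_j^L(x_j)-\prod_{j\ne i}f_j(x_j)\Big)\prod_{j\ne i}\jp{x_j}^{-\lambda}dx_j\Big| .
\]
For small $r>0$ write $s^{-\lambda}=K_0(s)+K_1(s)$ on $(0,1]$, with $K_0$ Lipschitz and $0\le K_1(s)\le s^{-\lambda}\chi_{\{s<r\}}$. Fix $\lambda'\in(\lambda,n-k+1)$, $\lambda'\ne0$. By \eqref{mom} with exponent $\lambda'$, the term with $K_1(D)$ is at most $Cr^{\lambda'-\lambda}\omega$.

In the term with $K_0(D)$, replace $x_j$ by $L^{-1}x_j$ in the first product. The Jacobians and the weights $\jp{x_j}$ contribute factors $1+O(t)$. By multilinearity, $D$ changes by $O(t)$. So this term is at most $C_rt$.

Choosing $r$ small gives $\omega\lesssim t$. Translations now show that $f_j$ has a locally Lipschitz representative with $|\nabla f_j|\lesssim F$. Rotations and dilations give $|x||\nabla f_j|\lesssim F$.
\end{proof}

To prove symmetry we differentiate $J$ along a continuous Steiner symmetrisation. This way of treating critical points is due to Brock \cite{Br}, and was used for interaction energies in \cite{CHVY}. We need only the following infinitesimal statement.

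\begin{lemma}\label{box}
Let $x'$ have the properties listed after \eqref{fibre}, and write $Q=Q_{x'}$. For a box $P=\prod_j(-r_j,r_j)$ and $b\in\R^{k+1}$ put
\[
\Psi(b)=\int_{b+P}\big(\Delta(x')^2+Q(z)\big)^{-\lambda/2}dz .
\]
Then $\Psi\in C^1$ and $\lambda\,b\cdot\nabla\Psi(b)\le0$, with equality only if $Q(b)=0$.
\end{lemma}

\begin{proof}
Each $\partial_j\Psi$ is a difference of integrals over two faces of the box. These are continuous in $b$: for $k<n$ the integrand is smooth, and for $k=n$ we have $\lambda<1$ and no coefficient of the linear form vanishes.

Let $V(\tau,s)=|\{z\in P:Q(\tau b+z)\le s^2\}|$ and $\varphi(s)=(\Delta(x')^2+s^2)^{-\lambda/2}$. Then
\[
\Psi(\tau b)-\Psi(b)=\int_0^\infty\big(V(\tau,s)-V(1,s)\big)(-\varphi'(s))\,ds,
\]
and $-\varphi'$ has the sign of $\lambda$. The function $V(\cdot,s)$ is even, and it is log-concave by the Brunn--Minkowski inequality. So $V(\tau,s)\ge V(1,s)$ for $0\le\tau\le1$, which proves the inequality.

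Suppose $Q(b)>0$. By the parallelogram law, $s_1^2:=\sup_{b+P}Q\ge\sup_PQ+Q(b)$. Hence $0<V(1,s)<|P|=V(0,s)$ for $s$ in an interval just below $s_1$. For these $s$, log-concavity gives
\[
V(\tau,s)-V(1,s)\ge(1-\tau)\,V(1,s)\log\frac{V(0,s)}{V(1,s)} .
\]
Dividing by $1-\tau$ and letting $\tau\uparrow1$ gives strict inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
By \eqref{mom}, the listed functions are solutions. Conversely, let $(f_j)$ be a solution. By Lemmas \ref{bounds} and \ref{lip}, the $f_j$ are positive and continuous, and tend to zero at infinity. Fix a nonempty level set $U=\{f_0>t_0\}$ with $t_0>0$. After an admissible map, its centroid is $0$ and, if $k=n$, the matrix $\int_Uxx^{\mathsf T}dx$ is a multiple of the identity.

Fix a direction $e$ and write $x=(x',z)$. Let $\Omega_j$ be the set of triples $(x',t,I)$, where $t>0$ and $I=(b-r,b+r)$ is a component of the bounded open set $\{z:f_j(x',z)>t\}$. Give $\Omega_j$ the measure $dx'\,dt$ times counting measure. (Components are indexed measurably by the first rational they contain in a fixed enumeration.)

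By the coarea formula in $z$, for almost every triple both endpoints avoid the null set on which \eqref{EL} fails. Thus
\begin{equation}\label{ends}
H_j(x',b+r)=H_j(x',b-r)=t^{p-1}\qquad\text{a.e.\ on }\Omega_j .
\end{equation}
Since $2|b|\le|b+r|+|b-r|$, the same formula gives
\begin{equation}\label{abs}
\int_{\Omega_j}|b|\,t^{p-1}\le\int_{\R^n}|z|\,f_j^{p-1}|\partial_zf_j|\,dx\lesssim\int F^p\,dx<\infty .
\end{equation}

Insert $f_j(x',z)=\int_0^\infty\sum_I\chi_I(z)\,dt$, $j\ne i$, in the definition of $H_i$. Each point of $\Omega_0\times\dots\times\Omega_k$ determines a function $\Psi$ as in Lemma \ref{box}, and a vector of centres $b=(b_0,\dots,b_k)$. By \eqref{ends},
\[
0=\sum_i\int_{\Omega_i}b_i\big[H_i(x_i',b_i+r_i)-H_i(x_i',b_i-r_i)\big]
=\int_{\Omega_0\times\dots\times\Omega_k}b\cdot\nabla\Psi(b).
\]
Fubini's theorem applies because the face integrals are nonnegative and \eqref{abs} holds. By Lemma \ref{box}, $Q_{x'}(b)=0$ almost everywhere.

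Fix a typical point of $\Omega_1\times\dots\times\Omega_k$. It determines an affine function $\ell$ on $e^\perp$, constant if $k<n$, with $b_j=\ell(x_j')$ for $j\ge1$ and with $b=\ell(x')$ a.e.\ on $\Omega_0$. The last property shows that $\ell$ does not depend on the point chosen. So $b=\ell(x')$ a.e.\ on every $\Omega_j$. Disjoint intervals have different centres, so almost every nonempty section of a level set is a single interval centred at $\ell(x')$. By continuity, $z\mapsto f_j(x',\ell(x')+z)$ is symmetric decreasing for all $x'$ and $j$.

The volume preserving affine map $(x',z)\mapsto(x',2\ell(x')-z)$ therefore preserves $U$. It fixes the centroid, so $\ell(0)=0$. If $k<n$, this gives $\ell=0$. If $k=n$, the map also preserves $\int_Uxx^{\mathsf T}dx$, so it is orthogonal. Since it sends $e$ to $-e$, it preserves $e^\perp$, and again $\ell=0$.

As $e$ was arbitrary, the $f_j$ are symmetric decreasing, and Theorem \ref{radial} applies. The constants $c_j$ are equal, because $\|f_j\|_p^p=J(f_0,\dots,f_k)$ for every $j$. Their value is fixed by \eqref{mom}.
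\end{proof}

\section{Sharp versions of the inequalities}

\begin{theorem}\label{main}
Let $1\le k\le n$, $\lambda<n-k+1$, $\lambda\ne0$, and $\frac1p=1-\frac{k\lambda}{n(k+1)}$. For nonnegative, nonzero $f_j\in L^p(\R^n)$,
\[
\int_{(\R^n)^{k+1}}\frac{f_0(x_0)\cdots f_k(x_k)}{\Delta(x_0,\dots,x_k)^{\lambda}}\,dx
\le C_{n,k,\lambda}\prod_{j=0}^k\|f_j\|_p\qquad\text{if }\lambda>0,
\]
and the opposite inequality holds if $\lambda<0$. Here $C_{n,k,\lambda}$ is given by \eqref{const}. Equality holds if and only if
\[
f_j(x)=c_j\big(1+|Lx|^2\big)^{-\frac{n(k+1)}{2kp}}\quad\text{a.e.},\qquad 0\le j\le k,
\]
where $c_j>0$, and $L$ is a similarity if $k<n$ and an invertible affine map if $k=n$.
\end{theorem}

\begin{proof}
By Theorems \ref{exist} and \ref{radial}, $(F,\dots,F)$ is an optimiser, and hence so are the listed tuples. By \eqref{mom}, $J(F,\dots,F)=Z^{k+1}B(\lambda)$. Also $\|F\|_p^{k+1}=Z^{k+1-k\lambda/n}$. This gives the constant. By Theorems \ref{exist} and \ref{class}, there are no other optimisers.
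\end{proof}

We end with the two limits in Question 3. In these we find the best constants and exhibit optimisers, but do not classify all cases of equality.

\begin{corollary}\label{log}
Let $g_0,\dots,g_k$ be probability densities on $\R^n$ with $g_j\log g_j$ and $g_j\log\jp x$ integrable. Then
\[
\int\prod_jg_j(x_j)\log\Delta\,dx+\frac1{2S}\sum_j\int g_j\log g_j
\ge\frac12\sum_{i=0}^{k-1}\Big[\frac{\Gamma'}{\Gamma}\Big(\frac{n-i}2\Big)-\frac{\Gamma'}{\Gamma}(S)\Big]-\frac kn\log Z .
\]
Equality holds for $g_j=Z^{-1}\jp x^{-2S}$.
\end{corollary}

\begin{proof}
Let $X_j$ be independent with densities $g_j$, and put $Y=\Delta(X_0,\dots,X_k)\prod g_j(X_j)^{1/(2S)}$. The left side is $\mathbb E\log Y$. For small $\lambda>0$, Theorem \ref{main} with $f_j=g_j^{1/p}$ says that $\mathbb EY^{-\lambda}\le C_{n,k,\lambda}$. Together with the hypotheses and $D\le1$, this shows that $\log Y$ is integrable. Jensen's inequality gives $\mathbb E\log Y\ge-\lambda^{-1}\log C_{n,k,\lambda}$, and we let $\lambda\downarrow0$. For the stated densities, $\mathbb EY^{-\lambda}=C_{n,k,\lambda}$ for all $\lambda$ near $0$, and differentiating gives equality.
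\end{proof}

\begin{corollary}\label{sup}
Let $1\le k\le n$ and $0<r<\infty$. For nonnegative $g_j\in L^r(\R^n)$,
\[
\prod_{j=0}^k\|g_j\|_r\le Z^{\frac{k+1}r}\,
\sup_{x_0,\dots,x_k}\ \prod_{j=0}^kg_j(x_j)\,\Delta(x_0,\dots,x_k)^{\frac{n(k+1)}{kr}} .
\]
Equality holds for $g_j=\jp x^{-2S/r}$.
\end{corollary}

\begin{proof}
We may assume that $\|g_j\|_r=1$. Put $M=\sup\Delta\prod g_j(x_j)^{r/(2S)}$. Theorem \ref{main} with $\lambda=-\gamma<0$ and $f_j=g_j^{r/p}$ gives
\[
M^\gamma\ge J(f_0,\dots,f_k)\ge Z^{-k\gamma/n}B(-\gamma).
\]
By Stirling's formula $B(-\gamma)^{1/\gamma}\to1$ as $\gamma\to\infty$, so $M\ge Z^{-k/n}$. Raising this to the power $2S/r$ proves the inequality. For $g_j=\jp x^{-2S/r}$ the left side is $Z^{(k+1)/r}$, while the supremum is $\sup D^{2S/r}\le1$. So equality holds.
\end{proof}

For $k=1$ we have $Z=2^{-n}|\mathbb S^n|$, and for $k=n$ we have $Z=\frac12|\mathbb S^n|$. These give the two sharp constants of \cite{Chen}.

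\end{document}
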